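\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\div{\mathrm{div}}
\def\<{\langle}
\def\>{\rangle}
\def\fin{f_{\mathrm{in}}}
\def\Fin{F_{\mathrm{in}}}
\def\QFP{Q_{\mathrm{FP}}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\cQ{\mathcal{Q}}
\def\sD{\mathsf{D}}

\begin{document}

\title{Thermalization and Landau damping for large data\\ in the stochastically forced Vlasov--Poisson equation}
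\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time behavior of the Vlasov--Poisson equation on the three-dimensional torus in an external electric field which is white in time and H\"older continuous in space, with a small exponent. The field may be arbitrarily weak, the interaction may have either sign, and the initial datum is any bounded density of finite energy. Every solution approaches a homogeneous Maxwellian of linearly growing temperature, almost surely, in strong norms and at an algebraic rate, and the self-consistent field tends to zero. No collisions are needed. If Fokker--Planck collisions are added, the estimates are uniform in their frequency up to the collision time. We also obtain a diffusion-approximation theorem, in strong norms, for this nonlinear equation.
\end{abstract}

{\bf Keywords:} diffusion-approximation, Vlasov--Poisson equation, Landau damping, Kraichnan noise\medskip

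{\bf MSC Number:} 35Q83 (35R60 60H15 35B40)

\tableofcontents

\section{Introduction}

\subsection{Kinetic equations}

Let $\T^3=(\R/2\pi\Z)^3$, with Lebesgue measure normalized to have mass one. Given $\nu\in[0,1]$, we study the probability density $f_t(x,v)$ on $\T^3\times\R^3$ governed by the Stratonovich equation
\begin{equation}\label{eq:VP}
df+(v\cdot\nabla_xf+E\cdot\nabla_vf)\,dt+\nabla_vf\circ dW=\nu\QFP f\,dt,\qquad f_0=\fin,
\end{equation}
where $\QFP f=\div_v(\nabla_vf+vf)$. Our main interest is the collisionless case $\nu=0$. The field $E$ is self-consistent:
\begin{equation}\label{eq:E}
E=-\nabla_x\Phi*\rho,\qquad \rho=\int_{\R^3}f\,dv.
\end{equation}
The potential $\Phi$ is real, even, of mean zero, and its Fourier coefficients satisfy $|\hat\Phi_k|\leq\mu|k|^{-2}$ for some $\mu>0$. This covers the Coulomb and Newton interactions, with any coupling constant. The external force is the time derivative of a centered Gaussian field $W_t(x)$ with covariance
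\begin{equation}\label{eq:cov}
\E\left[W_t(x)\otimes W_s(y)\right]=(t\wedge s)\sum_{l\in\Z^3\setminus\{0\}}c_l\,e_l\otimes e_l\,e^{il\cdot(x-y)},\qquad e_l=\frac{l}{|l|}.
\end{equation}
The coefficients $c_l\geq0$ depend only on $|l|$, and we assume that
\begin{equation}\label{eq:spectrum}
\lim_{|l|\to\infty}|l|^{3+2\alpha}c_l=c_\infty\in(0,\infty),\qquad 0<\alpha\leq\frac1{100}.
\end{equation}
Thus $W_t$ is an electrostatic field of Kraichnan type, H\"older continuous of every order less than $\alpha$. Its intensity $\kappa=\frac16\sum_lc_l$ may be as small as one wishes.

The external force heats the gas, so that velocities are of order $t^{1/2}$ at time $t$. When $\nu=0$, the rescaled density
\begin{equation}\label{eq:rescale}
f^\eps_t(x,v)=\eps^{-3}f_{t/\eps^2}(x,v/\eps)
\end{equation}
solves, with a field $W^\eps$ of the same law as $W$,
\begin{equation}\label{eq:rescaled}
df^\eps+\Big(\frac1{\eps^3}v\cdot\nabla_xf^\eps+\frac1\eps E^\eps\cdot\nabla_vf^\eps\Big)dt+\nabla_vf^\eps\circ dW^\eps=0.
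\end{equation}
The natural guess is that $f^\eps$ becomes independent of $x$ and follows the heat equation $\partial_tF=\kappa\Delta_vF$. The difficulty is that the nonlinear term in \eqref{eq:rescaled} is singular. Moreover, for a fixed datum $\fin$, the bounds on $E$ given by the energy grow with time. We prove nevertheless that the guess is correct, for all data.

\subsection{Trajectories}

The characteristics of \eqref{eq:VP} are, formally,
\begin{equation}\label{eq:traj}
dX_t=V_t\,dt,\qquad dV_t=(E_t(X_t)-\nu V_t)\,dt+dW_t(X_t)+\sqrt{2\nu}\,dB_t,
\end{equation}
where $B$ is a Brownian motion independent of $W$. The function $f_t$ is the density of the law of $(X_t,V_t)$ conditionally on $W$. All the particles see the same field $W$, and we take no average over it.

If $\nu=0$ and the fields are smooth, \eqref{eq:traj} defines a flow which preserves the volume. The entropy and the $L^p$ norms of $f_t$ are then constant, and strong convergence to a spreading Maxwellian is impossible. Some roughness of $W$ is therefore essential to the results below.

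\subsection{Main results}

\paragraph{Notation.} We write $\|\cdot\|$ and $\<\cdot,\cdot\>$ for the norm and the scalar product of $L^2(\T^3\times\R^3)$, and $\hat f_k(v)$ for the Fourier coefficients in $x$. Sobolev norms only count derivatives in $x$:
\[
\|f\|_{H^s}^2=\sum_{k\in\Z^3}\<k\>^{2s}\|\hat f_k\|^2_{L^2(\R^3)},\qquad \<k\>=(1+|k|^2)^{1/2}.
\]
For a function of $x$ alone, $\|\cdot\|_{H^s}$ is the usual norm on $\T^3$. We set
\[
\bar f=\int_{\T^3}f\,dx,\qquad f_{\neq}=f-\bar f,\qquad K(f)=\iint|v|^2f\,dx\,dv.
\]
The time interval is $I_\nu=[0,1/\nu]$, with $I_0=[0,\infty)$. The Maxwellian and its temperature are
\[
M_\theta(v)=(2\pi\theta)^{-3/2}e^{-|v|^2/2\theta},\qquad \theta_t=2(\kappa+\nu)\int_0^te^{-2\nu s}ds.
\]
In particular, $\theta_t=2\kappa t$ when $\nu=0$. For $t\in I_\nu$, the norm $\|M_{\theta_t}\|$ is of order $t^{-3/4}$. Solutions to \eqref{eq:VP} are bounded martingale solutions which satisfy the energy inequality, see Definition~\ref{def:sol}. They exist by Proposition~\ref{prop:exist}.

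\begin{theorem}[Thermalization]\label{th:main}
There is an absolute constant $\delta>0$ with the following property. Assume \eqref{eq:spectrum}, and let $\fin$ be a bounded probability density with $K(\fin)<\infty$. Then, for all $n\in\N$ and $T\geq1$, every solution to \eqref{eq:VP} satisfies
\begin{equation}\label{eq:main}
\|f_t-M_{\theta_t}\|_{L^1}+t^{3/4}\|f_t-M_{\theta_t}\|_{L^2}+\|E_t\|_{H^{1/3}}\leq t^{-\delta}\quad\mbox{for all }t\in I_\nu\mbox{ with }t\geq T,
\end{equation}
with probability at least $1-C_nT^{-n}$. The constant $C_n$ depends only on $n$, $\mu$, $(c_l)$, $\|\fin\|_{L^\infty}$ and $K(\fin)$. It does not depend on $\nu\in[0,1]$.
\end{theorem}

When $\nu=0$, \eqref{eq:main} therefore holds almost surely after a random time, and this time has finite moments of all orders. We deduce the exact growth of the temperature and of the entropy.

\begin{corollary}\label{cor:H}
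Let $f$ be as in Theorem~\ref{th:main}.
\begin{enumerate}
\item If $\nu=0$, then, almost surely, as $t\to\infty$,
\[
\iint f_t\log\frac{f_t}{M_{2\kappa t}}\to0,\qquad \frac{K(f_t)}{6\kappa t}\to1,\qquad -\iint f_t\log f_t=\frac32\log(4\pi e\kappa t)+o(1).
\]
\item If $T\geq1$ and $0<\nu\leq1/T$, then, with $C$ independent of $\nu$ and $T$,
\[
2\nu\,\E\int_0^T\|\nabla_vf_t\|^2dt\geq\|\fin\|^2-CT^{-3/2}.
\]
\end{enumerate}
\end{corollary}

By the second item, nearly all of $\|\fin\|^2$ is dissipated in a time which does not depend on the collision frequency. In the variables \eqref{eq:rescale}, Theorem~\ref{th:main} concerns data which concentrate at $v=0$. We can also prescribe the datum in these variables.

\begin{theorem}[Diffusion-approximation]\label{th:DA}
Assume \eqref{eq:spectrum} and $\nu=0$. Let $\Fin(x,v)$ be a bounded probability density with $K(\Fin)<\infty$. For $\eps\in(0,1]$, let $f^\eps$ be any solution to \eqref{eq:rescaled} with datum $\Fin$, and let $F_t=e^{\kappa t\Delta_v}\bar F_{\mathrm{in}}$. Then, for $0<t_0<t_1$ and $n\in\N$, there is a constant $C$ independent of $\eps$ such that
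\[
\P\Big(\sup_{t\in[t_0,t_1]}\big[\|f^\eps_t-F_t\|_{L^1}+\|f^\eps_t-F_t\|_{L^2}+\|E^\eps_t\|_{H^{1/3}}\big]>\eps^\delta\Big)\leq C\eps^n.
\]
\end{theorem}

\begin{remark}[Diffusion-approximation for forced kinetic equations]
Debussche and Vovelle \cite{DV} derive the hydrodynamic limit of a linear collisional equation with a mixing force, in a negative Sobolev space. They point out three things which their method leaves open: strong convergence, entropy estimates and nonlinear equations. These questions are our starting point. We address them in a different regime, in which no collision operator imposes a local equilibrium.

Collisionless diffusion limits with a prescribed random field are proved in \cite{PV,GR,BB}. These works do not include a self-consistent field in the stochastic problem. Equation \eqref{eq:VP} with a smooth noise is studied by Bedrossian and Papathanasiou \cite{BP}, who prove local well-posedness. The closest rigorous result on diffusion limits is due to Flandoli and Luo \cite{FL}. They construct weak solutions and let the correlation length of the noise tend to zero. On bounded time intervals, subsequences then converge weakly to solutions of the Vlasov--Poisson equation with velocity diffusion. Here the noise is fixed, the time is unbounded and the convergence is strong.
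\end{remark}

\begin{remark}[Landau damping]
Without forcing, the field decays for small analytic or Gevrey perturbations of stable homogeneous equilibria \cite{MV,BMM}. It does not decay for general data, because of the BGK waves \cite{BGK}, which exist even close to equilibrium in low Sobolev norms \cite{LZ}. Theorem~\ref{th:main} requires no smallness, regularity or stability assumption. We know of no earlier description of the long-time behavior of all bounded solutions to a collisionless Vlasov--Poisson equation on $\T^3$.
\end{remark}

\begin{remark}[Cascade of entropy]
The idea that a cascade in phase space makes the heating of a nearly collisionless plasma irreversible comes from physics \cite{Sch,Ey}. Nastac et al.~\cite{Na} analyze it for test particles in one dimension, in a field with a spectrum like \eqref{eq:spectrum}. They observe that the noise acts on the spectrum of $f$ as a fractional diffusion in the spatial frequency. Formula \eqref{eq:jump} below is a form of this observation.

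For transport in $x$ by Kraichnan noise, the coercivity of the It\^o terms in negative Sobolev norms was found by Coghi and Maurelli \cite{CM} and developed in \cite{GGM,DGP}. We borrow this idea in Section~\ref{sec:super}. Applications to active scalars are given in \cite{GLP,LT}. In our case the noise controls only $\nabla_vf$, the phase space is unbounded, and the a priori bounds on the nonlinearity deteriorate with time.
\end{remark}

\begin{remark}[Limitations]
We expect the theorems to hold for all $\alpha<1$, but our proof falls well short of this range. It loses a power $t^{16\alpha}$ in the dissipation, and it needs this loss to be smaller than $t^{1/6}$. The threshold on $\alpha$ is absolute, however: it does not depend on the datum, on the coupling or on the amplitude of the noise. The proof gives $\delta=1/4000$, which is certainly not optimal. We do not address uniqueness; the results apply to every solution.
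\end{remark}

The paper is organized as follows. Section~\ref{sec:field} contains the properties of the force field. In Section~\ref{sec:sol} we define the solutions and bound their energy. In Section~\ref{sec:diss} we prove a dissipation estimate which holds in the presence of a large self-consistent field. Section~\ref{sec:DA} gives the proofs of the main results. Solutions are constructed in Appendix~\ref{app:exist}.

\section{Rough force field}\label{sec:field}

\subsection{Covariance}

Choose one representative $l$ in each pair $\{l,-l\}$ with $c_l>0$, and enumerate as $(\sigma_j)$ the vector fields
\[
\sqrt{2c_l}\,e_l\cos(l\cdot x),\qquad\sqrt{2c_l}\,e_l\sin(l\cdot x).
\]
If $(\beta_j)$ are independent Brownian motions, $W=\sum_j\sigma_j\beta_j$ has the covariance \eqref{eq:cov}. The symmetries of the lattice give
\begin{equation}\label{eq:kappa}
\sum_j\sigma_j(x)\otimes\sigma_j(x)=\sum_lc_l\,e_l\otimes e_l=2\kappa\,\mathrm{Id}.
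\end{equation}
We denote by $\tilde G(k,\eta)$ the unitary Fourier transform of $G$ in $(x,v)$, and we identify a Fourier multiplier with its symbol.

\begin{lemma}\label{lem:cov}
Let $b(k,\eta)$ be a bounded, real, even symbol and let $G\in L^2(\T^3\times\R^3;\R^3)$. Then
\begin{align}
\sum_j\<\sigma_j\cdot G,b(\sigma_j\cdot G)\>&=\sum_{k,l}c_l\int b(k+l,\eta)\,|e_l\cdot\tilde G(k,\eta)|^2d\eta,\label{eq:jump}\\
\sum_j\|\sigma_j\cdot G\|_{H^{-1/10}}^2&\leq C\|G\|_{H^{-1/10}}^2.\label{eq:HS}
\end{align}
If $\Xi$ is a bounded linear form on $H^{7/10}(\T^3;\R^3)$, of norm $|\Xi|$, then
\begin{equation}\label{eq:bessel}
\sum_{j\geq J}\Xi(\sigma_j)^2\leq C_J|\Xi|^2,
\end{equation}
where the constants $C_J$ are finite, independent of $\Xi$, and tend to $0$ as $J\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
We write the sine and the cosine in terms of $e^{\pm il\cdot x}$. The cross terms cancel when the two contributions are added, and this gives \eqref{eq:jump}. The estimate \eqref{eq:HS} then follows from
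\[
\sum_lc_l\<k+l\>^{-1/5}\leq C\<k\>^{-1/5}.
\]
To check this bound, we use $\sum c_l<\infty$ where $|k+l|\geq|k|/2$, and $c_l\leq C\<k\>^{-3}$ elsewhere. Finally, the $\sigma_j$ are orthogonal in $H^{7/10}$ and their squared norms $c_l\<l\>^{7/5}$ tend to zero. Bessel's inequality gives \eqref{eq:bessel}.
\end{proof}

\subsection{A superharmonic multiplier}\label{sec:super}

For $\lambda\geq1$, we introduce the following multipliers in the variable $x$:
\[
\Lambda(k)=(\lambda^2+|k|^2)^{1/2},\qquad m(k)=\frac{\lambda}{\Lambda(k)},\qquad a=m^{1/2}.
\]
We also define the matrices $S_k$ and the quadratic form $\cD_\lambda$ by
\[
S_k=\sum_lc_l\big(m(k)-m(k+l)\big)e_l\otimes e_l,\qquad \cD_\lambda(G)=\sum_k\int S_k\hat G_k\cdot\overline{\hat G_k}\,dv,
\]
where, in this formula only, the bar is complex conjugation. For $G\in L^2$, \eqref{eq:kappa} and \eqref{eq:jump} give
\begin{equation}\label{eq:Dito}
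\cD_\lambda(G)=2\kappa\|aG\|^2-\sum_j\|a(\sigma_j\cdot G)\|^2.
\end{equation}

\begin{lemma}\label{lem:super}
There is $\lambda_*\geq1$ such that $S_k\geq c_\infty m(k)\Lambda(k)^{-2\alpha}\,\mathrm{Id}$ for all $\lambda\geq\lambda_*$ and $k\in\Z^3$. Consequently,
\begin{equation}\label{eq:coercive}
\cD_\lambda(G)\geq c_\infty\|\Lambda^{-\alpha}aG\|^2.
\end{equation}
\end{lemma}

For $\lambda\geq\lambda_*$, the quantity $\cD_\lambda(G)\in[0,\infty]$ is thus defined for every distribution $G$, with the value $+\infty$ if some $\hat G_k$ is not in $L^2$.

\begin{proof}[Proof of Lemma~\ref{lem:super}]
Fix $k$ and a unit vector $\xi\in\R^3$, and write $\Lambda=\Lambda(k)$. Let $\zeta=(k,\lambda)/\Lambda$, a unit vector of $\R^4$. For $z\in\R^3$, set $r(z)=|\zeta+(z,0)|^{-1}$, so that $m(k+l)/m(k)=r(l/\Lambda)$. Since $c_{-l}=c_l$, we have
\begin{equation}\label{eq:riemann}
\frac{\Lambda^{2\alpha}}{m(k)}S_k\xi\cdot\xi=\Lambda^{-3}\sum_l|l|^{3+2\alpha}c_l\,\psi(l/\Lambda),\qquad
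\psi(z)=\frac{(z\cdot\xi)^2}{|z|^{5+2\alpha}}\Big(1-\frac{r(z)+r(-z)}2\Big).
\end{equation}
On $\{|z|\leq1/2\}$ the Hessian of $r$ has norm at most $16$, so the last factor in $\psi$ is bounded by $8|z|^2$ in absolute value. We also have $r(z)\leq\min(\Lambda,|z+k/\Lambda|^{-1})$ for all $z$.

Let $\tau>0$ be small. By these two bounds, the regions
\[
\{|z|<\tau\},\qquad\{|z|>1/\tau\},\qquad\{|z|>1/2,\ |z\pm k/\Lambda|<\tau\}
\]
contribute $O(\tau^{2\alpha}+\Lambda^{-2})$, both to the sum \eqref{eq:riemann} and to $\int\psi$. Outside these regions, $\psi$ and $\nabla\psi$ are bounded in terms of $\tau$ only. Hence the difference between \eqref{eq:riemann} and $c_\infty\int\psi$ tends to zero as $\lambda\to\infty$, uniformly in $k$ and $\xi$.

By Newton's theorem, the mean of $|z\pm k/\Lambda|^{-1}$ on the sphere $\{|z|=\varrho\}$ is at most $1/\varrho$. Therefore
\begin{align*}
\int\psi&\geq\frac{4\pi}3\Big(\int_{1/2}^\infty\varrho^{-1-2\alpha}d\varrho-3\int_{1/2}^\infty\varrho^{-2-2\alpha}d\varrho-8\int_0^{1/2}\varrho^{1-2\alpha}d\varrho\Big)\\
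&=\frac{4\pi}3\,4^\alpha\Big(\frac1{2\alpha}-\frac6{1+2\alpha}-\frac1{1-\alpha}\Big)>2.\qedhere
\end{align*}
\end{proof}

\section{Solutions to the kinetic equation}\label{sec:sol}

\subsection{Martingale solutions}

The energy of a density $f$ is
\[
\cE(f)=\frac12K(f)+P(f),\qquad P(f)=\frac12\sum_{k\neq0}\hat\Phi_k|\hat\rho_k|^2.
\]

\begin{definition}[Solution]\label{def:sol}
A solution to \eqref{eq:VP} consists of a filtered probability space satisfying the usual conditions, independent Brownian motions $(\beta_j)$ for this filtration, and an adapted process $(f_t)_{t\in I_\nu}$ with weakly continuous paths in $L^2$, such that the following holds almost surely, for all $t\in I_\nu$.
\begin{enumerate}
\item The function $f_t$ is a probability density, $f_t\leq e^{3\nu t}\|\fin\|_{L^\infty}$, and $\sup_{s\leq t}K(f_s)<\infty$.
\item For $\varphi\in C_c^\infty(\T^3\times\R^3)$, with $E$ given by \eqref{eq:E},
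\begin{align*}
\<f_t,\varphi\>=\<\fin,\varphi\>&+\int_0^t\<f_s,v\cdot\nabla_x\varphi+(E_s-\nu v)\cdot\nabla_v\varphi+(\kappa+\nu)\Delta_v\varphi\>\,ds\\
&+\sum_j\int_0^t\<f_s,\sigma_j\cdot\nabla_v\varphi\>\,d\beta_j(s).
\end{align*}
\item The energy inequality is satisfied:
\begin{equation}\label{eq:energy}
\cE(f_t)\leq\cE(\fin)+3(\kappa+\nu)t+\sum_j\int_0^t\<f_s,v\cdot\sigma_j\>\,d\beta_j(s).
\end{equation}
\end{enumerate}
A solution to \eqref{eq:rescaled} is the image by \eqref{eq:rescale} of a solution to \eqref{eq:VP} with $\nu=0$.
\end{definition}

The term $\kappa\Delta_v$ is the It\^o correction. In the formal balance of $\|f\|^2$ it is cancelled exactly by the quadratic variation of the noise.

\begin{proposition}[The Cauchy problem]\label{prop:exist}
For every $\nu\in[0,1]$ and every bounded probability density $\fin$ with $K(\fin)<\infty$, there is a solution to \eqref{eq:VP}.
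\end{proposition}

The proof is a standard compactness argument, given in Appendix~\ref{app:exist}.

\subsection{Bounds on the energy}

From here until Section~\ref{sec:conclusion}, we fix $A\geq1$ and consider a solution on $[0,T]$, where $T\geq1$ and
\begin{equation}\label{eq:standing}
\nu T\leq1,\qquad\|\fin\|_{L^\infty}\leq A,\qquad K(\fin)\leq AT.
\end{equation}
The notation $X\lesssim Y$ means $X\leq CY$, with $C$ deterministic and depending only on $A$, $\mu$ and $(c_l)$. For a random variable $X$ and a number $Y>0$, both depending on $T$, we write
\[
X\prec Y\quad\mbox{if}\quad\P(X>T^\gamma Y)\leq C_{\gamma,n}T^{-n}\quad\mbox{for all }\gamma>0,\ n\in\N.
\]
The constants $C_{\gamma,n}$ must be uniform in $T$, in $\nu$ and in the solution. This relation, familiar in random matrix theory, is stable under finite sums and products. To establish it, we may assume that $T$ is large.

If $\cM$ is a continuous local martingale starting from $0$, then $\exp(\pm2\chi\cM-2\chi^2\<\cM\>)$ are supermartingales. Hence
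\begin{equation}\label{eq:expmart}
\P\Big(\sup_t\big(|\cM_t|-\chi\<\cM\>_t\big)>\ell/\chi\Big)\leq2e^{-2\ell},\qquad\chi,\ell>0.
\end{equation}
With $\chi=1/Y$, this shows that
\begin{equation}\label{eq:martprec}
\<\cM\>_T\prec Y^2\quad\Longrightarrow\quad\sup_{t\leq T}|\cM_t|\prec Y.
\end{equation}

\begin{lemma}\label{lem:interp}
Let $f$ be a probability density with $f\lesssim1$. Then
\begin{equation}\label{eq:E710}
\|E\|_{H^{7/10}}\lesssim K(f)^{3/5},\qquad|P(f)|\lesssim K(f)^{1/2}.
\end{equation}
If $F\geq0$ is a function of $v$ alone, then
\begin{equation}\label{eq:E13}
\|f-F\|_{L^1}+\|E\|_{H^{1/3}}\lesssim\|f-F\|^{4/7}\big(K(f)+K(F)\big)^{3/7}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
We have $\rho\lesssim R^3+R^{-2}\int|v|^2f\,dv$ for all $R>0$. Optimizing in $R$ gives $\|\rho\|_{L^{5/3}}\lesssim K(f)^{3/5}$. Then \eqref{eq:E710} follows from the embeddings $L^{5/3}\subset H^{-3/10}$ and $L^{6/5}\subset H^{-1}$, and from $\|\rho\|_{L^{6/5}}\leq\|\rho\|_{L^{5/3}}^{5/12}$.

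Let $u=|f-F|$. The same argument, with $R^{3/2}\|u\|_{L^2_v}$ in place of $R^3$, gives
\[
\int u\,dv\lesssim\|u\|_{L^2_v}^{4/7}\Big(\int|v|^2u\,dv\Big)^{3/7}.
\]
By H\"older's inequality, the norm of $\int u\,dv$ in $L^{7/5}(\T^3)$ is bounded by the right-hand side of \eqref{eq:E13}. This is enough, since $L^{7/5}\subset H^{-2/3}$ and $F$ generates no field.
\end{proof}

\begin{proposition}\label{prop:K}
Let $K_*=1+\sup_{t\leq T}K(f_t)$. For $\ell>0$, we have $K_*\lesssim T(1+\ell)$ with probability at least $1-2e^{-2\ell}$. In particular, $K_*\prec T$ and $K_*$ has moments of all orders.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:K}]
Let $\cM$ be the local martingale in \eqref{eq:energy}. By \eqref{eq:standing} and \eqref{eq:E710}, we have $1+K(f_t)\leq CT+4\cM_t$. By Jensen's inequality and \eqref{eq:kappa}, $\<\cM\>_T\leq2\kappa TK_*$. We apply \eqref{eq:expmart} with $\chi=(16\kappa T)^{-1}$. With the stated probability, we obtain $K_*\leq CT+\frac12K_*+64\kappa T\ell$.
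\end{proof}

\subsection{Removal of the friction and truncation}\label{sec:trunc}

Let $p=p_t=e^{\nu t}\in[1,e]$ and $\kappa_\nu=\kappa+\nu$. We replace $f_t(x,v)$ by $p^{-3}f_t(x,v/p)$, and \emph{we keep the name $f$ for this new function until Section~\ref{sec:conclusion}}. The density $\rho$ and the field $E$ are unchanged, and $K(f_t)\lesssim K_*$. The equation becomes, in It\^o form,
\begin{equation}\label{eq:ito}
df+p^{-1}v\cdot\nabla_xf\,dt+p\,\div_v(Ef)\,dt+p\sum_j\div_v(\sigma_jf)\,d\beta_j=p^2\kappa_\nu\Delta_vf\,dt.
\end{equation}

Let $w(v)=w_0(v/L)$, where $L\geq1$ and $w_0$ is a smooth function with values in $[0,1]$, equal to $1$ for $|v|\leq1$ and to $0$ for $|v|\geq2$. We set
\[
g=wf,\qquad h=f\nabla w,\qquad G=w\nabla_vf=\nabla_vg-h.
\]
For the moment $G$ is only a distribution. If $U$ is a vector field on $\T^3$, the product $U\cdot G$ stands for $\div_v(Ug)-U\cdot h$. Multiplying \eqref{eq:ito} by $w$, we get
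\begin{equation}\label{eq:g}
dg+p^{-1}v\cdot\nabla_xg\,dt+pE\cdot G\,dt+p\sum_j\sigma_j\cdot G\,d\beta_j=p^2\kappa_\nu\big(\div_v(G-h)+f\Delta w\big)dt.
\end{equation}
The errors due to the truncation satisfy
\begin{equation}\label{eq:trunc}
\|h\|^2+\|f\Delta w\|\lesssim L^{-2},\qquad\|f-g\|^2\lesssim K_*L^{-2}.
\end{equation}

\section{Dissipation}\label{sec:diss}

We study the evolution of $\|ag\|^2$, which is roughly the part of $\|g\|^2$ carried by the frequencies $|k|\leq\lambda$. By Lemma~\ref{lem:super}, the noise acts on this quantity like a velocity diffusion of size $\lambda^{-2\alpha}$. The self-consistent field acts only through a commutator, of size $\lambda^{-7/10}$. When $\lambda$ is a large power of $T$, the second effect is negligible, while the first has lost only a small power of $T$.

\subsection{A commutator estimate}

The following lemma is a quantitative commutator estimate, in the spirit of \cite{DL}.

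\begin{lemma}\label{lem:comm}
For $U\in H^{7/10}(\T^3)$ and $\phi\in L^\infty(\T^3)$, the commutator $[a,U]\phi=a(U\phi)-U\,a\phi$ satisfies
\[
\|\Lambda^\alpha[a,U]\phi\|_{L^2(\T^3)}\lesssim\lambda^{\alpha-7/10}\|U\|_{H^{7/10}}\|\phi\|_{L^\infty}.
\]
Moreover, $\|a\phi\|_{L^\infty}\leq\|\phi\|_{L^\infty}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
On periodic functions, $a=(1-\lambda^{-2}\Delta_x)^{-1/4}$ is the convolution over $\R^3$ with $\mathcal G_\lambda=\lambda^3\mathcal G(\lambda\,\cdot)$, where $\mathcal G$ is the Bessel kernel of order $1/2$. This kernel is a probability density, and $|y|(\mathcal G+|\nabla\mathcal G|)$ is integrable, see \cite[Chapter~V]{St}. This gives the bound in $L^\infty$. For smooth $U$, we have
\begin{align*}
[a,U]\phi(x)&=\int\mathcal G_\lambda(y)\big(U(x-y)-U(x)\big)\phi(x-y)\,dy,\\
\nabla[a,U]\phi(x)&=\int\nabla\mathcal G_\lambda(y)\big(U(x-y)-U(x)\big)\phi(x-y)\,dy-\nabla U(x)\,a\phi(x).
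\end{align*}
Since $\|U(\cdot-y)-U\|_{L^2}\leq|y|\|\nabla U\|_{L^2}$, it follows that
\[
\|[a,U]\phi\|_{L^2}\leq2\|U\|_{L^2}\|\phi\|_{L^\infty},\qquad\|\Lambda[a,U]\phi\|_{L^2}\lesssim\|U\|_{H^1}\|\phi\|_{L^\infty}.
\]
We interpolate these two bounds on the linear map $U\mapsto[a,U]\phi$. This controls $\Lambda^{7/10}[a,U]\phi$ in $L^2$, and we conclude because $\Lambda\geq\lambda$.
\end{proof}

\subsection{Balance of the low frequencies}

Let $\lambda\geq\lambda_*$ and $L\geq1$ be such that
\[
\omega:=\lambda^{2\alpha-7/5}L^3\leq1.
\]
When $\cD_\lambda(G)<\infty$, we define a linear form on $H^{7/10}(\T^3;\R^3)$ by
\begin{equation}\label{eq:Xi}
\Xi(U)=\<\Lambda^\alpha[a,U]g,\Lambda^{-\alpha}a\nabla_vg\>+\<U\cdot h,a^2g\>.
\end{equation}
Its norm satisfies
\begin{equation}\label{eq:Xibound}
|\Xi|\lesssim\omega^{1/2}\big(\cD_\lambda(G)^{1/2}+L^{-1}\big)+K_*^{11/15}L^{-5/3}.
\end{equation}
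For the first term of \eqref{eq:Xi}, this follows from Lemma~\ref{lem:comm}, applied for each $|v|\leq2L$, together with \eqref{eq:coercive} and \eqref{eq:trunc}. The second term is $\lesssim L^{-1}\int|U|\rho_L\,dx$, where $\rho_L=\int_{L\leq|v|\leq2L}f\,dv$. We estimate it by means of $H^{7/10}\subset L^{15/4}$ and
\[
\|\rho_L\|_{L^{15/11}}\leq\|\rho_L\|_{L^\infty}^{4/15}\|\rho_L\|_{L^1}^{11/15}\lesssim L^{4/5}(K_*L^{-2})^{11/15}.
\]
From \eqref{eq:Xibound}, \eqref{eq:E710} and \eqref{eq:bessel}, we deduce
\begin{align}
2p|\Xi(E)|&\leq\tfrac14\cD_\lambda(G)+C\big(\omega K_*^{6/5}+L^{-2}+K_*^{4/3}L^{-5/3}\big),\label{eq:XiE}\\
\sum_j\Xi(\sigma_j)^2&\lesssim\omega\,\cD_\lambda(G)+\omega L^{-2}+K_*^{22/15}L^{-10/3}.\label{eq:Xisigma}
\end{align}

\begin{proposition}\label{prop:balance}
There is a constant $C_T$, independent of $\lambda$ and $L$, such that
\begin{equation}\label{eq:finite}
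\E\int_0^T\big(\nu\|aG\|^2+\cD_\lambda(G)\big)dt\leq C_T.
\end{equation}
Moreover,
\begin{equation}\label{eq:balance}
d\|ag\|^2+p^2\big(2\nu\|aG\|^2+\cD_\lambda(G)\big)dt=R\,dt+2p\,\Xi(E)\,dt+2p\sum_j\Xi(\sigma_j)\,d\beta_j,
\end{equation}
where $R=2p^2\kappa_\nu\big(\|ah\|^2+\<a(f\Delta w),ag\>\big)$ satisfies $|R|\lesssim L^{-2}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:balance}]
\textbf{Step 1. Regularized identity.} A superscript $r$ denotes the convolution in $v$ with a standard mollifier at scale $r\leq1$. This operation commutes with $a$ and with the multiplication by functions of $x$. By \eqref{eq:g}, each $\hat g^r_k$ is an It\^o process in $L^2(\R^3)$. We apply It\^o's formula to $m(k)\|\hat g_k^r\|^2_{L^2}$ and sum over $k$.

We have $\|(v\hat g_k)^r-v\hat g_k^r\|_{L^2}\leq r\|\hat g_k\|_{L^2}$ and $|k|m(k)\leq\lambda$. As the multiplication by $ik\cdot v$ is skew-adjoint, the transport term contributes $O(r\lambda)$. For $U=E$ and $U=\sigma_j$, we use $\<U\,ag^r,\nabla_vag^r\>=0$ and find
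\[
-\<a(U\cdot G^r),ag^r\>=\Xi^r(U),
\]
where $\Xi^r$ is \eqref{eq:Xi} with $g^r,h^r$ in place of $g,h$. Since $\nabla_vg=G+h$, the right-hand side of \eqref{eq:g} contributes $-2p^2\kappa_\nu\|aG^r\|^2+R^r$, with the obvious definition of $R^r$. The quadratic variation contributes $p^2\sum_j\|a(\sigma_j\cdot G^r)\|^2$. By \eqref{eq:Dito}, we obtain \eqref{eq:balance} for the regularized functions, with an additional term $O(r\lambda)\,dt$.\medskip

\textbf{Step 2. Limit $r\to0$.} The bounds \eqref{eq:Xibound}--\eqref{eq:Xisigma} hold for $\Xi^r$ and $G^r$. For fixed $r$, the quantity $\cD_\lambda(G^r)$ is bounded, so the stochastic integral is a martingale. We take the expectation and use \eqref{eq:XiE} and Proposition~\ref{prop:K}. This gives \eqref{eq:finite} for $G^r$ when $r\leq1/\lambda$, and then for $G$ by lower semi-continuity.

Once \eqref{eq:finite} is known, $G^r$ converges to $G$ in the norm which appears in \eqref{eq:finite}, and $\cD_\lambda(G^r)\leq\cD_\lambda(G)$. For each fixed $U$, we have $\Xi^r(U)\to\Xi(U)$, because $[a,U]g^r=([a,U]g)^r$. The tails of the sum over $j$ are controlled uniformly in $r$ by \eqref{eq:bessel}. By dominated convergence, all the time integrals converge in probability, uniformly on $[0,T]$. Since $\|ag^r_t\|\to\|ag_t\|$ for every $t$, we obtain \eqref{eq:balance}.
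\end{proof}

\begin{corollary}\label{cor:mono}
Almost surely, $t\mapsto\|f_t\|$ is non-increasing on $[0,T]$. If $\nu>0$, then
\begin{equation}\label{eq:L2id}
\|f_t\|^2+2\nu\int_0^tp_s^2\|\nabla_vf_s\|^2ds=\|\fin\|^2.
\end{equation}
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
We take $L=\lambda^{1/3}$ and let $\lambda\to\infty$, so that $\omega\to0$. By \eqref{eq:Xibound} and \eqref{eq:finite}, the integral of the right-hand side of \eqref{eq:balance} tends to zero in probability, uniformly on $[0,T]$. Along a subsequence, the convergence is almost sure. As $\|ag_t\|\to\|f_t\|$ for every $t$, the monotonicity follows.

If $\nu>0$, \eqref{eq:finite} shows that $\E\int_0^T\|\nabla_vf\|^2dt<\infty$. Then $G$ and $aG$ converge to $\nabla_vf$ in this norm, and $\E\int_0^T\cD_\lambda(G)\,dt\to0$ by \eqref{eq:Dito} and \eqref{eq:kappa}. This gives \eqref{eq:L2id}.
\end{proof}

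\subsection{Dissipation estimate}

We now fix the parameters
\begin{equation}\label{eq:param}
L=T^{23/10},\qquad\Gamma=T^{4/25},\qquad N=T^{-5/12},
\end{equation}
and we set
\[
\sD=\|\nabla_vg\|^2_{H^{-1/10}}+L^{-2}.
\]
By \eqref{eq:trunc}, $\|G\|^2_{H^{-1/10}}+\|h\|^2\lesssim\sD$. Given deterministic $s\in[0,T]$ and $y\in[0,3/2]$, we consider the hypothesis
\begin{equation}\label{eq:H}
\|f_s\|^2\prec Y,\qquad Y:=T^{y-3/2}.
\end{equation}
By Corollary~\ref{cor:mono}, it implies $\sup_{t\in[s,T]}\|f_t\|^2\prec Y$. It is always satisfied with $y=3/2$. The value $y=0$ corresponds to the size of the Maxwellian.

\begin{proposition}\label{prop:diss}
We have $\E\int_0^T\sD\,dt<\infty$. Under \eqref{eq:H},
\begin{equation}\label{eq:diss}
\int_s^T\sD\,dt\prec\Gamma Y.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:diss}]
Let $\lambda_i=2^i\lambda_*T^8$, $i\geq0$. As $8(2\alpha-\frac75)+\frac{69}{10}<-4$, we have $\omega\leq T^{-4}$ for each $\lambda=\lambda_i$. We apply \eqref{eq:coercive} with $\lambda_0$ to the frequencies $|k|\leq\lambda_0$, and with $\lambda_i$ to the frequencies $\lambda_{i-1}<|k|\leq\lambda_i$. This gives
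\begin{equation}\label{eq:dyadic}
\|G\|^2_{H^{-1/10}}\lesssim\lambda_0^{2\alpha}\cD_{\lambda_0}(G)+\sum_{i\geq1}\lambda_i^{2\alpha-1/5}\cD_{\lambda_i}(G)\lesssim\Gamma\sum_{i\geq0}2^{-i/10}\cD_{\lambda_i}(G),
\end{equation}
where we have used $16\alpha\leq4/25$. The first assertion follows from \eqref{eq:finite}.

We now integrate \eqref{eq:balance} over $[s,T]$, with $\lambda=\lambda_i$. We bound the drift by \eqref{eq:XiE}. To the stochastic integral we apply \eqref{eq:expmart}, with $\chi=T^{3/2}$ and $\ell=T^\gamma+i$, where $\gamma>0$. Since $\chi\omega\leq T^{-5/2}$, the contribution of the first term of \eqref{eq:Xisigma} is absorbed by the left-hand side when $T$ is large. Outside an event of probability at most $Ce^{-2T^\gamma}$, we thus have, for all $i$,
\begin{equation}\label{eq:each}
\int_s^T\cD_{\lambda_i}(G)\,dt\lesssim\|f_s\|^2+(T^\gamma+i)T^{-3/2}+Z,
\end{equation}
where
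\[
Z=T\big(T^{-4}K_*^{6/5}+L^{-2}+K_*^{4/3}L^{-5/3}\big)+T^{5/2}K_*^{22/15}L^{-10/3}.
\]
By Proposition~\ref{prop:K},
\[
Z\prec T^{-9/5}+T^{-18/5}+T^{-3/2}+T^{-37/10}\lesssim Y.
\]
We insert \eqref{eq:each} in \eqref{eq:dyadic}. As $\gamma$ is arbitrary, this proves \eqref{eq:diss}.
\end{proof}

\section{Thermalization and diffusion-approximation}\label{sec:DA}

Let $\Pi$ be the projection on the velocity frequencies $|\eta|\leq N$, with $N$ as in \eqref{eq:param}. The map $f\mapsto\Pi\bar f$ is an orthogonal projection in $L^2$. The rest of the proof has three steps.
\begin{enumerate}
\item \textbf{Fluctuations.} Free transport turns the bound on $\nabla_vg$ into a bound on $f_{\neq}$, and into a much better bound on $\Pi f_{\neq}$. See Section~\ref{sec:fluct}.
\item \textbf{Spatial average.} Only $\Pi f_{\neq}$ enters the equation for $\Pi\bar f$. Once $\|f\|$ is small enough, $\Pi\bar f$ therefore follows the heat equation. See Section~\ref{sec:mean}.
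\item \textbf{Iteration.} These estimates lower the exponent $y$ in \eqref{eq:H} by a fixed amount. After finitely many steps we reach $y=0$, and the convergence follows. See Sections~\ref{sec:iter} and~\ref{sec:cv}.
\end{enumerate}

\subsection{Bounds on the fluctuations}\label{sec:fluct}

We use quadratic correctors of the kind which appears in hypocoercivity \cite{Vi} and in the commutator method for averaging lemmas \cite{JLT}. Let $u_k\in(0,|k|^{-9/10}]$ and $N_k>0$ depend only on $|k|$. We set $b(0,\eta)=0$ and, for $k\neq0$,
\[
b(k,\eta)=u_k\arctan\Big(\frac{e_k\cdot\eta}{N_k}\Big).
\]
This symbol is real and even, and $k\cdot\nabla_\eta b\geq0$. The associated quadratic form is
\[
\cQ_b=\sum_{k\neq0}\int k\cdot\nabla_\eta b\,|\tilde g|^2d\eta=\sum_{k\neq0}\int\frac{|k|u_kN_k}{N_k^2+(e_k\cdot\eta)^2}|\tilde g(k,\eta)|^2d\eta.
\]
Recall that the product maps $H^{s_1}(\T^3)\times H^{s_2}(\T^3)$ into $H^{s_1+s_2-3/2}(\T^3)$ when $s_1,s_2<3/2$ and $s_1+s_2>0$, see \cite[Chapter~2]{BCD}. Applying this for each $v$, we get
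\begin{align}
|\<U\cdot G,\phi\>|&\lesssim\|U\|_{H^{7/10}}\,\sD^{1/2}\,\|\phi\|_{H^{9/10}},\label{eq:prod1}\\
|\<U\cdot G,\phi\>|&\lesssim\|U\|_{H^{1/3}}\,\sD^{1/2}\,\|\phi\|_{H^{4/3}}.\label{eq:prod2}
\end{align}

\begin{lemma}\label{lem:corrector}
Under \eqref{eq:H}, there is a random variable $Z_b\prec\Gamma Y$ such that
\[
\int_s^T\cQ_b\,dt\lesssim Z_b+\int_s^T|\<E\cdot G,bg\>|\,dt.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:corrector}]
By Proposition~\ref{prop:diss}, each $\hat g_k$ is almost surely in $L^2(0,T;H^1(\R^3))$. By \eqref{eq:g}, \eqref{eq:prod1} and \eqref{eq:HS}, its drift is in $L^2(0,T;H^{-1}(\R^3))$ and its noise coefficient is in $L^2(0,T;\ell^2(L^2(\R^3)))$. The operator $b(k,\cdot)$ is bounded on all the Sobolev spaces of $\R^3$. We may thus apply It\^o's formula for Gelfand triples \cite[Theorem~4.2.5]{LR}, after polarization and localization. Summing over $k$, we obtain
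\begin{align*}
d\<g,bg\>+p^{-1}\cQ_b\,dt={}&-2p\<E\cdot G,bg\>\,dt-2p\sum_j\<\sigma_j\cdot G,bg\>\,d\beta_j\\
&+2p^2\kappa_\nu\big(\<f\Delta w,bg\>-\<G-h,b\nabla_vg\>\big)dt\\
&+p^2\sum_j\<\sigma_j\cdot G,b(\sigma_j\cdot G)\>\,dt.
\end{align*}
The summation is justified by monotone convergence for $\cQ_b$, and by \eqref{eq:prod1} and the following bounds for the other terms.

We have $|b|\lesssim\<k\>^{-9/10}$, whatever the value of $N_k$. By \eqref{eq:trunc} and \eqref{eq:HS}, the last two lines are $\lesssim\sD\,dt$ in absolute value, so their integral is $\prec\Gamma Y$. Next, $\|bg\|_{H^{9/10}}\lesssim\|f_s\|$ on $[s,T]$. Hence the boundary terms are $\prec Y$. By \eqref{eq:prod1} and \eqref{eq:bessel}, the quadratic variation of the stochastic integral is
\[
\lesssim\|f_s\|^2\int_s^T\sD\,dt\prec\Gamma Y^2.
\]
We conclude by \eqref{eq:martprec}.
\end{proof}

The estimates \eqref{eq:E710} and \eqref{eq:E13}, the latter with $F=0$, show that under \eqref{eq:H}
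\begin{equation}\label{eq:B}
\sup_{[s,T]}\|E\|_{H^{7/10}}\prec T^{3/5},\qquad\sup_{[s,T]}\|E\|_{H^{1/3}}\prec B:=Y^{2/7}T^{3/7}=T^{2y/7}.
\end{equation}

\begin{proposition}\label{prop:fluct}
Under \eqref{eq:H}, we have
\begin{align}
\frac1T\int_s^T\|f-\Pi\bar f\|^2dt&\prec T^{-1/150}\,Y,\label{eq:fluct}\\
\int_s^T\|\Pi f_{\neq}\|^2_{H^{-1/3}}\,dt&\prec NB^{3/2}\Gamma Y.\label{eq:averaging}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:fluct}]
By \eqref{eq:trunc}, $\int_0^T\|f-g\|^2dt\prec T^{-13/5}\leq NY$. It is therefore sufficient to prove both estimates for $g$. We apply Lemma~\ref{lem:corrector} three times.\medskip

\textbf{Step 1. Estimate in $L^2$.} Take $u_k=|k|^{-9/10}$ and $N_k=|k|^{1/10}$. For $k\neq0$,
\[
k\cdot\nabla_\eta b=\frac{N_k^2}{N_k^2+(e_k\cdot\eta)^2}\geq1-|k|^{-1/5}|\eta|^2,\qquad|b|\leq\frac{|\eta|}{|k|}.
\]
Thus $\|g_{\neq}\|^2\lesssim\cQ_b+\sD$ and $\|bg\|_{H^{9/10}}\lesssim\sD^{1/2}$. By \eqref{eq:prod1}, \eqref{eq:B} and \eqref{eq:diss},
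\[
\int_s^T\|g_{\neq}\|^2dt\prec T^{3/5}\Gamma Y.
\]
We also have $\|\bar g-\Pi\bar g\|^2\leq N^{-2}\sD=T^{5/6}\sD$. Since $\frac35<\frac56$ and $\frac56+\frac4{25}=1-\frac1{150}$, this proves \eqref{eq:fluct}.\medskip

\textbf{Step 2. Estimate in $H^{-1/3}$.} Take $u_k=|k|^{-5/3}$ and $N_k=1$. Now
\[
k\cdot\nabla_\eta b\geq|k|^{-2/3}(1-|\eta|^2),\qquad|b|\leq|k|^{-5/3}|\eta|.
\]
Thus $\|g_{\neq}\|^2_{H^{-1/3}}\lesssim\cQ_b+\sD$ and $\|bg\|_{H^{4/3}}\lesssim\sD^{1/2}$. By \eqref{eq:prod2} and \eqref{eq:B},
\begin{equation}\label{eq:step2}
\int_s^T\|g_{\neq}\|^2_{H^{-1/3}}\,dt\prec B\,\Gamma Y.
\end{equation}

\textbf{Step 3. Velocity averaging.} Take $u_k=|k|^{-5/3}$ and $N_k=N$. For $|\eta|\leq N$, we have $k\cdot\nabla_\eta b\geq|k|^{-2/3}/(2N)$. Thus
\[
\|\Pi g_{\neq}\|^2_{H^{-1/3}}\lesssim N\cQ_b,\qquad\|bg\|_{H^{4/3}}\lesssim\|g_{\neq}\|_{H^{-1/3}}.
\]
By \eqref{eq:prod2}, the Cauchy--Schwarz inequality, \eqref{eq:diss} and \eqref{eq:step2},
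\[
\int_s^T|\<E\cdot G,bg\>|\,dt\prec B\,(\Gamma Y)^{1/2}(B\,\Gamma Y)^{1/2}.
\]
This proves \eqref{eq:averaging}.
\end{proof}

\subsection{Equation for the spatial average}\label{sec:mean}

Let $\vartheta_t=2\kappa_\nu\int_0^tp_{t'}^2\,dt'=p_t^2\theta_t$. For $t>s$, we set
\[
F^s_t=M_{\vartheta_t-\vartheta_s}*\bar f_s.
\]
This is the solution to $\partial_tF=p^2\kappa_\nu\Delta_vF$ which starts from $\bar f_s$ at time $s$. Since $\bar f_s$ is a probability density,
\begin{equation}\label{eq:heat}
\|F^s_t\|\lesssim(t-s)^{-3/4},\qquad\|\partial_tF^s_t\|\lesssim(t-s)^{-7/4}.
\end{equation}

\begin{proposition}\label{prop:mean}
Under \eqref{eq:H},
\begin{equation}\label{eq:mean}
\sup_{t\in[s,T]}\|\Pi(\bar f_t-F^s_t)\|^2\prec T^{y-1/4-1/150}\,Y.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Let $z=\Pi(\bar f-F^s)$ and $q=\|\Pi f_{\neq}\|^2_{H^{-1/3}}$. We integrate \eqref{eq:ito} in $x$ and apply $\Pi$. This gives $z_s=0$ and
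\[
dz=p^2\kappa_\nu\Delta_vz\,dt-p\,\div_v\Pi\overline{Ef}\,dt-p\sum_j\div_v\Pi\overline{\sigma_jf}\,d\beta_j.
\]
This is an equation in the range of $\Pi$, on which $\nabla_v$ is bounded by $N\leq1$. The fields $E$ and $\sigma_j$ have mean zero, so
\[
\|\Pi\overline{Ef}\|^2\leq\|E\|^2_{H^{1/3}}\,q,\qquad\sum_j\|\Pi\overline{\sigma_jf}\|^2=\sum_lc_l\|\Pi\hat f_l\|_{L^2}^2\lesssim q.
\]
We apply It\^o's formula to $\|z\|^2$. In the term $2p\<\nabla_vz,\Pi\overline{Ef}\>$, the factor $\nabla_vz$ is absorbed by the dissipation $2p^2\kappa_\nu\|\nabla_vz\|^2$. We obtain
\[
\|z_t\|^2\leq C\int_s^T\big(1+\|E\|^2_{H^{1/3}}\big)q\,dt'+\cM_t,\qquad\<\cM\>_T\lesssim N^2\sup_{[s,T]}\|z\|^2\int_s^Tq\,dt',
\]
where $\cM$ is a local martingale. By \eqref{eq:B} and \eqref{eq:averaging}, the first integral is $\prec NB^{7/2}\Gamma Y$. Since $\|z_t\|\leq2\|f_s\|$, we also have
\[
\<\cM\>_T\prec N^3B^{3/2}\Gamma Y^2\leq(NB^{7/2}\Gamma Y)^2.
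\]
By \eqref{eq:martprec}, $\sup\|z\|^2\prec NB^{7/2}\Gamma Y$. It remains to note that $B^{7/2}=T^y$ and $N\Gamma=T^{-1/4-1/150}$.
\end{proof}

\subsection{Decay of the quadratic norm}\label{sec:iter}

The next result plays the role of Nash's estimate for parabolic equations.

\begin{proposition}\label{prop:nash}
Under the sole assumption \eqref{eq:standing}, we have $\|f_T\|^2\prec T^{-3/2}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:nash}]
For $0\leq i\leq450$, let $s_i=iT/450$ and $y_i=\frac32-\frac i{300}$. We show by induction that \eqref{eq:H} holds for $(s,y)=(s_i,y_i)$. The case $i=0$ follows from $\|\fin\|^2\leq A$, and the case $i=450$ is the statement.

Assume the property at rank $i<450$. Let $J$ be the second half of the interval $[s_i,s_{i+1}]$. By Corollary~\ref{cor:mono},
\begin{equation}\label{eq:induction}
\|f_{s_{i+1}}\|^2\leq\frac1{|J|}\int_J\|f-\Pi\bar f\|^2dt+\sup_J\|\Pi\bar f\|^2.
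\end{equation}
The first term is $\prec T^{y_{i+1}-3/2}$ by \eqref{eq:fluct}. For the second term we distinguish two cases.

If $y_i>1/4$, then $y_{i+1}\geq1/4$, because $y_{375}=1/4$. The Fourier transform of a probability density is bounded, hence
\[
\|\Pi\bar f\|^2\lesssim N^3=T^{1/4-3/2}\leq T^{y_{i+1}-3/2}.
\]
If $y_i\leq1/4$, then \eqref{eq:heat} and \eqref{eq:mean} give
\[
\sup_J\|\Pi\bar f\|^2\prec T^{-3/2}+T^{y_i-1/150-3/2}\lesssim T^{y_{i+1}-3/2}.
\]
In both cases, \eqref{eq:induction} gives the property at rank $i+1$.
\end{proof}

\subsection{Strong convergence}\label{sec:cv}

\begin{proposition}\label{prop:cv}
Assume that \eqref{eq:H} holds with $s\leq T/8$ and $y=1/300$. Then
\[
\sup_{t\in[T/2,T]}\|f_t-F^s_t\|\prec T^{-3/4-1/1800}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:cv}]
Since $N^2T=T^{1/6}$, the norm $\|F^s_t-\Pi F^s_t\|$ decays faster than any power of $T$, uniformly for $t\in[T/4,T]$. By \eqref{eq:mean} and \eqref{eq:fluct}, we have therefore
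\begin{equation}\label{eq:two}
\sup_{[T/4,T]}\|\Pi\bar f-F^s\|\prec T^{-3/4-1/8},\qquad X:=\frac1T\int_{T/4}^T\|f-F^s\|^2dt\prec T^{-3/2-1/300}.
\end{equation}
We remove the time average by monotonicity. Let $\tau=T^{-1/900}$, which is less than $1/4$ for large $T$. For $t\in[T/2,T]$, Corollary~\ref{cor:mono} and \eqref{eq:heat} give
\[
\|f_t\|\leq\frac1{\tau T}\int_{t-\tau T}^t\|f_{t'}\|\,dt'\leq\|F^s_t\|+C\tau T^{-3/4}+(X/\tau)^{1/2}.
\]
By \eqref{eq:two}, $(X/\tau)^{1/2}\prec\tau T^{-3/4}$. It follows that
\[
\sup_{[T/2,T]}\|f\|\prec T^{-3/4},\qquad\sup_{[T/2,T]}\big(\|f\|-\|\Pi\bar f\|\big)\prec\tau T^{-3/4}.
\]
By orthogonality, $\|f_t-\Pi\bar f_t\|^2=\|f_t\|^2-\|\Pi\bar f_t\|^2$. The supremum of this quantity over $[T/2,T]$ is thus $\prec\tau T^{-3/2}$. We conclude by the first estimate in \eqref{eq:two}.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{th:main}]
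We take $A=1+\|\fin\|_{L^\infty}+K(\fin)$, so that \eqref{eq:standing} holds for all $T\geq1$ in $I_\nu$. We first work with the function $f$ of Section~\ref{sec:trunc}. Let $s=T^{449/450}$, which is less than $T/8$ for large $T$. We apply Propositions~\ref{prop:K} and~\ref{prop:nash} with $s$ in place of $T$. As $s$ is a fixed power of $T$, this gives
\[
K(f_s)\prec s,\qquad\|f_s\|^2\prec s^{-3/2}=T^{1/300-3/2}.
\]
Hence Proposition~\ref{prop:cv} applies.

The Fourier transforms of the probability densities $\bar f_s$ and $M_{\vartheta_s}$ differ by at most $C|\eta|(K(f_s)+s)^{1/2}$. For $t\geq T/2$, we have $\vartheta_t-\vartheta_s\geq\kappa T/2$. Therefore
\[
\sup_{t\in[T/2,T]}\|F^s_t-M_{\vartheta_t}\|^2\lesssim(K(f_s)+s)\int|\eta|^2e^{-\kappa T|\eta|^2/2}d\eta\prec T^{-3/2-1/450}.
\]
We combine this with Proposition~\ref{prop:cv} and return to the original unknown. The change of variable sends $M_{\vartheta_t}$ to $M_{\theta_t}$ and modifies the $L^2$ norm by a bounded factor. Using \eqref{eq:E13} for the second estimate, we get
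\begin{align*}
\sup_{t\in[T/2,T]}\|f_t-M_{\theta_t}\|&\prec T^{-3/4-1/1800},\\
\sup_{t\in[T/2,T]}\big(\|f_t-M_{\theta_t}\|_{L^1}+\|E_t\|_{H^{1/3}}\big)&\prec T^{-1/3150}.
\end{align*}
Let $\delta=1/4000$. The inequality in \eqref{eq:main} then holds on $[T/2,T]$, except with probability $C_nT^{-n}$. We apply this to the times $\min(2^iT,1/\nu)$, $i\geq1$, each value being taken once, and we add the probabilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:DA}]
In the original variables the datum is $\fin(x,v)=\eps^3\Fin(x,\eps v)$. Let $t\in[t_0,t_1]$ and $T=t/\eps^2$. For $\eps$ small, \eqref{eq:standing} holds with $A$ independent of $\eps$. Moreover $\|\fin\|^2=\eps^3\|\Fin\|^2\leq CT^{-3/2}$. Proposition~\ref{prop:cv} thus applies with $s=0$. After rescaling, and by \eqref{eq:E13}, it gives
\[
\sup_{[t/2,t]}\big(\|f^\eps-F\|_{L^1}+\|f^\eps-F\|_{L^2}+\|E^\eps\|_{H^{1/3}}\big)\prec T^{-1/3150}.
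\]
A finite number of intervals $[t/2,t]$ cover $[t_0,t_1]$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:H}]
Let $\nu=0$. By Proposition~\ref{prop:K} and the Borel--Cantelli lemma, $K(f_t)=O(t^{1+\delta/2})$ almost surely. Since $\<M_{\theta_t},v\cdot\sigma_j\>=0$, the Cauchy--Schwarz inequality and Theorem~\ref{th:main} give
\[
\sum_j\<f_t,v\cdot\sigma_j\>^2\leq2\kappa\|f_t-M_{\theta_t}\|_{L^1}\big(K(f_t)+3\theta_t\big)=O(t^{1-\delta/2}).
\]
The martingale in \eqref{eq:energy} has quadratic variation $O(t^{2-\delta/2})$. It is a time-changed Brownian motion, so it is $o(t)$. By \eqref{eq:energy} and \eqref{eq:E710}, we obtain $\limsup K(f_t)/\theta_t\leq3$.

Set $\phi_t(x,v)=\theta_t^{3/2}f_t(x,\theta_t^{1/2}v)$. We have just shown that $\limsup K(\phi_t)\leq K(M_1)$. By Theorem~\ref{th:main}, $\phi_t\to M_1$ in $L^2$. The positive part of $\phi_t\log\phi_t$ is bounded by $\phi_t^2$, so its integral converges. We apply Fatou's lemma to the negative part, and get $\limsup\iint\phi_t\log\phi_t\leq\int M_1\log M_1$. On the other hand,
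\[
0\leq\iint f_t\log\frac{f_t}{M_{\theta_t}}=\Big(\iint\phi_t\log\phi_t-\int M_1\log M_1\Big)+\frac12\big(K(\phi_t)-K(M_1)\big).
\]
Both terms on the right-hand side must therefore tend to zero. This proves the first item.

If $\nu>0$, the identity \eqref{eq:L2id} reads, for the original unknown,
\[
e^{-3\nu T}\|f_T\|^2+2\nu\int_0^Te^{-3\nu t}\|\nabla_vf_t\|^2dt=\|\fin\|^2.
\]
Since $\|f_T\|$ is bounded, Theorem~\ref{th:main} with $n=2$ gives $\E\|f_T\|^2\leq CT^{-3/2}$. The second item follows.
\end{proof}

\appendix

\section{Construction of solutions}\label{app:exist}

We prove Proposition~\ref{prop:exist}. The argument is close to the one used in \cite{FL} for a smooth noise.\medskip

\textbf{Step 1. Approximation.} We keep only the modes of length at most $n$ in $\Phi$ and in $W$. Then \eqref{eq:kappa} holds with a constant $\kappa^n\leq\kappa$, and $\kappa^n\to\kappa$. Consider \eqref{eq:traj}, where $(X_0,V_0)$ has density $\fin$ and is independent of $(W,B)$, and where the field $E^n$ is generated by the conditional law $f^n_t$ of $(X_t,V_t)$ given $W$. This is a McKean--Vlasov equation with common noise and Lipschitz coefficients, which is solved by Picard iteration.

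Once $E^n$ is known, \eqref{eq:traj} generates a flow of diffeomorphisms with Jacobian $e^{-3\nu t}$, see \cite{Ku}. Averaging over $B$, we see that $f^n_t$ has a density bounded by $e^{3\nu t}\|\fin\|_{L^\infty}$. It\^o's formula gives the weak formulation for the truncated coefficients, and the energy identity
\[
d\cE^n(f^n)=\big(3(\kappa^n+\nu)-\nu K(f^n)\big)dt+\sum_j\<f^n,v\cdot\sigma_j\>\,d\beta_j,
\]
where the sum runs over the modes which have been kept. The proof of Proposition~\ref{prop:K} applies. For each $T\in I_\nu$, all the moments of $K^n_T=\sup_{t\leq T}K(f^n_t)$ are thus bounded uniformly in $n$.\medskip

\textbf{Step 2. Tightness.} The processes $f^n$ take their values in a fixed ball of $L^2$, which is a compact metric space for the weak topology. Let $\varphi$ be a test function. By \eqref{eq:E710}, the drift of $\<f^n,\varphi\>$ on $[0,T]$ is bounded by $C_\varphi(1+K^n_T)$, and its noise coefficient is bounded in $\ell^2$. By Kolmogorov's criterion, $(f^n)$ is tight in the space of weakly continuous paths, with the topology of locally uniform convergence.

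We apply Skorokhod's theorem to $f^n$, to the Brownian motions, and to the variables $K^n_T$ for a sequence of times $T$ which exhausts $I_\nu$. Along a subsequence, and on a new probability space, all these objects converge almost surely. Let $f$ and $(\beta_j)$ be the limits. The $\beta_j$ are independent Brownian motions for the usual augmentation of the filtration generated by $f$ and $(\beta_j)$.\medskip

\textbf{Step 3. Limit.} Almost surely, $\sup_nK^n_T<\infty$. Hence each $f_t$ is a probability density, and the quantities $\hat\rho^n_k$ and $\<f^n,v\cdot\sigma_j\>$ converge. The densities $\rho^n$ are bounded in $H^{-3/10}$. It follows that $E^n_t\to E_t$ in $L^2$ and that the potential energies converge. The upper bound on $f$ is preserved, and $K$ is lower semi-continuous.

Since $\sum_j\|\sigma_j\|_{L^\infty}^2<\infty$, the integrands of the stochastic integrals converge almost surely in $L^2(0,T;\ell^2)$. The stochastic integrals then converge in probability, locally uniformly in time, see \cite{KP}; the terms with large $j$ are handled by It\^o's isometry and Doob's inequality. We can therefore pass to the limit in the weak formulation, and in the energy identity after dropping the term $-\nu K(f^n)$. This gives all the properties of Definition~\ref{def:sol}.\qed

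\begin{thebibliography}{99}

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin. \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem{BB} C.~Bardos and N.~Besse. Diffusion limit of the Vlasov equation in the weak turbulent regime. arXiv:2110.05914, 2021.

\bibitem{BMM} J.~Bedrossian, N.~Masmoudi and C.~Mouhot. Landau damping: paraproducts and Gevrey regularity. \emph{Ann. PDE} 2, 2016.

\bibitem{BP} J.~Bedrossian and S.~Papathanasiou. The Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems in stochastic electromagnetic fields: local well-posedness. arXiv:2211.03336, 2022.

\bibitem{BGK} I.~B.~Bernstein, J.~M.~Greene and M.~D.~Kruskal. Exact nonlinear plasma oscillations. \emph{Phys. Rev.} 108:546--550, 1957.

\bibitem{CM} M.~Coghi and M.~Maurelli. Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. arXiv:2308.03216, 2023.

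\bibitem{DV} A.~Debussche and J.~Vovelle. Diffusion-approximation in stochastically forced kinetic equations. \emph{Tunis. J. Math.} 3:1--53, 2021. arXiv:1707.07874.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98:511--547, 1989.

\bibitem{DGP} T.~D.~Drivas, L.~Galeati and U.~Pappalettera. Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211, 2025.

\bibitem{Ey} G.~L.~Eyink. Cascades and dissipative anomalies in nearly collisionless plasma turbulence. \emph{Phys. Rev. X} 8:041020, 2018.

\bibitem{FL} F.~Flandoli and D.~Luo. A scaling limit for Vlasov equations with electrostatic fluctuations. arXiv:2507.09922, 2025.

\bibitem{GGM} L.~Galeati, F.~Grotto and M.~Maurelli. Anomalous regularization in Kraichnan's passive scalar model. arXiv:2407.16668, 2024.

\bibitem{GLP} L.~Galeati, E.~Luongo and U.~Pappalettera. Anomalous properties of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897, 2026.

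\bibitem{GR} T.~Goudon and M.~Rousset. Stochastic acceleration in an inhomogeneous time random force field. \emph{Appl. Math. Res. Express}, 2009.

\bibitem{JLT} P.-E.~Jabin, H.-Y.~Lin and E.~Tadmor. Commutator method for averaging lemmas. \emph{Anal. PDE} 15, 2022.

\bibitem{Ku} H.~Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{KP} T.~G.~Kurtz and P.~Protter. Weak limit theorems for stochastic integrals and stochastic differential equations. \emph{Ann. Probab.} 19:1035--1070, 1991.

\bibitem{LZ} Z.~Lin and C.~Zeng. Small BGK waves and nonlinear Landau damping. \emph{Comm. Math. Phys.} 306:291--331, 2011.

\bibitem{LR} W.~Liu and M.~R\"ockner. \emph{Stochastic Partial Differential Equations: An Introduction}. Springer, 2015.

\bibitem{LT} D.~Luo and B.~Tang. Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus. arXiv:2611.12003, 2026.

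\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. \emph{Acta Math.} 207:29--201, 2011.

\bibitem{Na} M.~L.~Nastac, R.~J.~Ewart, W.~Sengupta, A.~A.~Schekochihin, M.~Barnes and W.~D.~Dorland. Phase-space entropy cascade and irreversibility of stochastic heating in nearly collisionless plasma turbulence. arXiv:2310.18211, 2023.

\bibitem{PV} F.~Poupaud and A.~Vasseur. Classical and quantum transport in random media. \emph{J. Math. Pures Appl.} 82:711--748, 2003.

\bibitem{Sch} A.~A.~Schekochihin et al. Gyrokinetic turbulence: a nonlinear route to dissipation through phase space. arXiv:0806.1069, 2008.

\bibitem{St} E.~M.~Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{Vi} C.~Villani. Hypocoercivity. \emph{Mem. Amer. Math. Soc.} 202, no.~950, 2009.

\end{thebibliography}

\end{document}
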